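\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SE}{SE}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Construction of stably transitive extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
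We prove the stable transitivity conjecture of Melbourne, Ni\c{t}ic\u{a} and T\"or\"ok for all connected Lie groups of polynomial growth, and we show that it is false for general Lie groups. More precisely, let $X$ be a hyperbolic basic set and $G$ a connected Lie group of polynomial growth. Among the H\"older cocycles $X \to G$ that cannot be conjugated into a proper subsemigroup with nonempty interior, an open and dense set gives topologically transitive skew products. This covers all nilpotent groups, and the Euclidean groups in every dimension. For $G = \SL_2(\R)$ we exhibit an open set of counterexamples. The main tool is the greedy procedure by which Smilga produced infinitely many affine maps with bounded Margulis invariants.
\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

Let $f : X \to X$ be a hyperbolic basic set and $G$ a connected Lie group. A continuous map $\beta : X \to G$, called a \emph{cocycle}, defines an \emph{extension}
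\[F : X \times G \to X \times G, \qquad F(x, g) = (fx, \beta(x) g).\]
We call $F$ (or $\beta$) \emph{transitive} if for any two nonempty open sets $\mathcal{O}, \mathcal{O}'$ there is $n \geq 1$ such that $F^n \mathcal{O}$ meets $\mathcal{O}'$. For compact $G$, the study of this property goes back to Brin \cite{Bri75}, and transitivity is typical. For noncompact $G$ the orbits may all drift to infinity, and one would like to know every robust reason for this to happen.

Two cocycles are \emph{cohomologous} if $\beta'(x) = c(fx)\beta(x)c(x)^{-1}$ for some continuous $c : X \to G$; their extensions are then conjugate. A cocycle with values in a proper subsemigroup with nonempty interior is never transitive. Melbourne, Ni\c{t}ic\u{a} and T\"or\"ok \cite{MNT05} proposed that this is essentially the only obstruction.

\begin{conjecture}[Stable transitivity]
Let $X$ be a hyperbolic basic set and $G$ a connected Lie group. Among the H\"older cocycles that are not cohomologous to a cocycle with values in a maximal subsemigroup with nonempty interior, the transitive ones contain a H\"older open and dense set.
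\end{conjecture}

The survey \cite{NT15} describes the work done on this question. Stable transitivity has been established, in various regularity classes, for the following groups:
\begin{itemize}
\item compact groups and $\R^k$ \cite{PP97, NP05, FMT05}, and their direct products \cite{MNT05, MNT06};
\item the Euclidean groups $\SE(n) = \SO(n) \ltimes \R^n$ with $n$ even (Melbourne and Nicol for $n \geq 4$; see \cite{MNT05, MNT06});
\item the Heisenberg groups \cite{NT14}.
\end{itemize}
For $\SE(n)$ with $n$ odd, and more generally for $K \ltimes \R^n$ with $K$ compact, a \emph{residual} set of transitive cocycles was obtained in \cite{MNT09}. To our knowledge the conjecture has remained open for these groups, already for $\SE(3)$, and for general nilpotent groups. Related algebraic results on subsemigroups are due to Lawson \cite{Law87} and to Abels and Vinberg \cite{AV20}.

All these groups have polynomial growth, and we treat the whole class at once. The method comes from a different subject. To show that certain affine groups cannot act properly, Smilga \cite{Smi18} considers a vector-valued invariant of words, the Margulis invariant, which is additive up to a bounded error. When increments are available in all directions, and are large compared with the error, he keeps this invariant bounded by always appending a block that points back towards the origin. (The scalar case is due to Abels, Margulis and Soifer \cite{AMS02}.) We apply this procedure to orbit segments, one abelian layer of $G$ at a time.

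\subsection{Basic notations}

Throughout, $f$ is a $C^1$ diffeomorphism of a Riemannian manifold, and $X$ is an infinite, compact, locally maximal hyperbolic set on which $f$ is transitive. We use the following standard facts \cite{KH95}. The set $X$ contains a periodic point $p$ and a point $q \neq p$ homoclinic to $p$. Let $W^s_\eps(x)$ be the set of $y \in X$ with $d(f^n x, f^n y) \leq \eps$ for all $n \geq 0$, and define $W^u_\eps(x)$ in the same way with $f^{-1}$. For an adapted metric, there are $\lambda \in (0,1)$ and $\eps_0 > 0$ such that:
\begin{itemize}
\item $d(f^n x, f^n y) \leq \lambda^n d(x, y)$ for $y \in W^s_{\eps_0}(x)$ and $n \geq 0$, and likewise for $W^u_{\eps_0}$ and $f^{-n}$;
\item for $x, y \in X$ close enough, $W^u_{\eps_0}(x) \cap W^s_{\eps_0}(y)$ is a single point $[x, y]$. It depends continuously on $(x,y)$, and lies at distance $O(d(x, y))$ from $x$ and $y$.
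\end{itemize}

We choose a Euclidean norm on the Lie algebra $\mathfrak{g}$ of $G$, and an exponent $\alpha \in (0, 1]$. Then we write:
\begin{itemize}
\item $|g|$ for the distance from $g$ to the identity $e$ in the right-invariant Riemannian metric, so that $|gh| \leq |g| + |h|$ and $|g^{-1}| = |g|$;
\item $O_R$ for the compact set $\{|g| \leq R\}$;
\item $C^\alpha(X, G)$ for the space of $\alpha$-H\"older cocycles, in which the sets $\{\beta e^{\eta} : \|\eta\|_{C^\alpha} < \eps\}$, with $\eta : X \to \mathfrak{g}$, form a basis of neighborhoods of $\beta$;
\item $\hat{X} := X \times G$, and $F^n(x, g) = (f^n x, \beta^n(x) g)$ for $n \in \Z$.
\end{itemize}
The group $G$ acts on $\hat{X}$ by right translations, which commute with $F$.

\subsection{Statement of main result}

\begin{mainthm}
Let $G$ be a connected Lie group of polynomial growth. Suppose that $\beta \in C^\alpha(X, G)$ satisfies the following conditions:
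\begin{enumerate}[label=(\roman*)]
\item \label{itm:sign} for every nonzero continuous homomorphism $\psi : G \to \R$, there are $p \in X$ and $n \geq 1$ with $f^n p = p$ and $\psi(\beta^n(p)) < 0$;
\item \label{itm:access} $\beta$ is accessible, in the sense of Definition~\ref{def:accessible}.
\end{enumerate}
Then $\beta$ is transitive. Moreover, condition \ref{itm:sign} is open, and condition \ref{itm:access} holds on an open dense subset of $C^\alpha(X, G)$. Consequently the Conjecture holds for $G$.
\end{mainthm}

Some hypothesis on $G$ is needed:

\begin{theorem}
\label{thm:counter}
The Conjecture is false for $G = \SL_2(\R)$. Over a hyperbolic automorphism of the $2$-torus, there is a nonempty $C^0$-open set of cocycles, containing an analytic one, none of which is transitive or cohomologous to a cocycle with values in a proper subsemigroup with nonempty interior.
\end{theorem}

A few remarks on the scope of these statements:
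\begin{itemize}
\item Condition \ref{itm:sign} is vacuous for $G = \SE(n)$, $n \geq 2$. So an open dense set of \emph{all} H\"older $\SE(n)$-cocycles is transitive.
\item The criterion for transitivity applies in particular to smooth cocycles. The density of \ref{itm:access}, however, is proved only in the H\"older and Lipschitz topologies; we make no claim of density in $C^r$ for $r > 1$.
\item The obstruction in Theorem~\ref{thm:counter} is topological. We do not decide whether the Conjecture can be repaired, for groups of exponential growth, by enlarging the list of obstructions.
\end{itemize}

\subsection{Strategy of the proof}

Section~\ref{sec:reduction} compares condition \ref{itm:sign} with the hypothesis of the Conjecture. Section~\ref{sec:paths} recalls the holonomies of a cocycle, and uses them to define \emph{paths}: orbits in which small corrections along unstable leaves are allowed. In Section~\ref{sec:accessible} we obtain the open dense set, by perturbing the holonomy around a sequence of shrinking quadrilaterals.

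The heart of the paper is Section~\ref{sec:bounded}. Let $V$ be a normal vector subgroup of $G$, and suppose that the extension by $G/V$ is transitive. A path that comes back to a fixed compact set modulo $V$ has a \emph{displacement} in $V$, which plays the role of the Margulis invariant. We find displacements pointing in all directions, and steer as in \cite[Section~5.3]{Smi18}. Smilga gets opposite increments by inverting words, which a forward orbit cannot do. We get them from periodic orbits if $V = G$, from the distortion of $V$ if it is central, and from rotations of $V$ otherwise.

In Section~\ref{sec:conclusion} we turn boundedness into recurrence, and recurrence into transitivity by Brin's argument \cite{Bri75}; an induction on $\dim G$ finishes the proof. Section~\ref{sec:counter} contains the counterexample.

\section{Reduction to a condition on periodic orbits}
\label{sec:reduction}

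We use the positive Liv\v{s}ic theorem \cite{Bou01}: if a H\"older function $\phi : X \to \R$ has a nonnegative sum along every periodic orbit, then $\phi + u \circ f - u \geq 0$ for some continuous $u$.

Let $\mathcal{S} \subset C^\alpha(X, G)$ be the set of cocycles considered in the Conjecture, and $\mathcal{U}$ the set of those satisfying \ref{itm:sign}. The following observations are well known; see \cite{MNT05}.

\begin{proposition}
\label{prop:reduction}
The set $\mathcal{U}$ is open and contains $\mathcal{S}$. Every transitive cocycle lies in $\mathcal{S}$.
\end{proposition}

\begin{proof}
The continuous homomorphisms $G \to \R$ form a finite-dimensional vector space. By compactness of its unit sphere, \ref{itm:sign} is witnessed by finitely many periodic orbits, so it is an open condition.

Suppose that \ref{itm:sign} fails for $\psi$. Choose $u$ with $\psi \circ \beta + u \circ f - u \geq 0$, and a one-parameter subgroup $\gamma$ with $\psi(\gamma(t)) = t$. Conjugating $\beta$ by $c = \gamma \circ u$ gives a cocycle with values in $\{\psi \geq 0\}$. This is a maximal subsemigroup with nonempty interior, so $\beta \notin \mathcal{S}$.

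Finally, suppose that a transitive cocycle takes its values in a subsemigroup $S$ with nonempty interior. The elements $\beta^n(x)$, $n \geq 1$, lie in $S$ and are dense in $G$. Hence $S \supset (\operatorname{int} S) \cdot S = G$.
\end{proof}

To prove the Conjecture for $G$, it is thus enough to find an open dense subset of $\mathcal{U}$ consisting of transitive cocycles.

\begin{assumption}
Until the end of Section~\ref{sec:conclusion}, the group $G$ has polynomial growth.
\end{assumption}

By Guivarc'h \cite{Gui73} and Jenkins \cite{Jen73}, this holds if and only if all eigenvalues of all the maps $\Ad g$ have modulus $1$. Such a group is amenable, and its quotients have polynomial growth. It acts on each irreducible subquotient of $\mathfrak{g}$ through a relatively compact group \cite{CG74}. So $\Ad G$ is block triangular with orthogonal diagonal blocks. Rescaling the blocks, we see that for every compact $Q \subset G$ and every $\kappa > 1$,
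\begin{equation}
\label{eq:subexp}
\|\Ad(g_1 \cdots g_n)\| \leq C(Q, \kappa)\, \kappa^n \qquad \text{for all } g_1, \ldots, g_n \in Q.
\end{equation}

\section{Holonomies and paths}
\label{sec:paths}

We first recall the standard construction of holonomies, with the estimates that we need. We then prove three lemmas on paths.

\begin{lemma}
\label{lem:holonomy}
Let $\beta \in C^\alpha(X, G)$. After decreasing $\eps_0$, the limits
\[H^s_{x,y} := \lim_{n \to +\infty} \beta^n(y)^{-1}\beta^n(x), \qquad H^u_{x,y} := \lim_{n \to -\infty} \beta^n(y)^{-1}\beta^n(x)\]
exist for $y \in W^s_{\eps_0}(x)$ and $y \in W^u_{\eps_0}(x)$ respectively, and are continuous in $(x, y)$. For $H = H^s$ or $H^u$, whenever the terms are defined:
\begin{enumerate}[label=(\alph*)]
\item $H_{y,z}H_{x,y} = H_{x,z}$ and $\beta^n(y) H_{x,y} = H_{f^n x, f^n y}\, \beta^n(x)$;
\item $|H_{x,y}| \leq C_1 d(x, y)^\alpha$ for some constant $C_1$;
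\item for every $\eps > 0$, all $\beta'$ in some neighborhood of $\beta$ satisfy, for $d(x,y)$ small enough,
\[\|\log H_{x,y}(\beta') - \log H_{x,y}(\beta)\| \leq \eps\, d(x, y)^\alpha.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $H^s$; for $H^u$, replace $F$ by $F^{-1}$. Put $d = d(x, y)$ and
\[\zeta_n := \Ad(\beta^n(x))^{-1} \log\big(\beta(f^n y)^{-1}\beta(f^n x)\big).\]
Then $\beta^n(y)^{-1}\beta^n(x) = e^{\zeta_0} \cdots e^{\zeta_{n-1}}$. Apply \eqref{eq:subexp} with $\kappa \lambda^\alpha < 1$. It gives $\|\zeta_n\| \leq C(\kappa\lambda^\alpha)^n d^\alpha$, with $C$ uniform in a neighborhood of $\beta$. So the product converges uniformly, (a) and (b) hold, and
\[\log H^s_{x,y} = \sum_{n \geq 0} \zeta_n + O(d^{2\alpha}).\]
The tail of this series, divided by $d^\alpha$, is uniformly small. For fixed $n$, replacing $\beta$ by $\beta e^\eta$ changes $\zeta_n$ by $O(\|\eta\|_{C^\alpha}\, d^\alpha)$. This gives (c).
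\end{proof}

We lift the local leaves to $\hat{X}$ by setting
\[\hat{W}^u_\eps(x, g) := \{(y, H^u_{x,y}\, g) : y \in W^u_\eps(x)\},\]
and similarly for $\hat{W}^s_\eps$.

\begin{definition}
\label{def:accessible}
A subset of $\hat{X}$ is \emph{saturated} if it is invariant under $F^{\pm 1}$ and contains the leaves $\hat{W}^s_\eps(\hat{x})$ and $\hat{W}^u_\eps(\hat{x})$ of all its points. (By invariance, the choice of the small number $\eps$ does not matter.) We call $\beta$ \emph{accessible} if the only nonempty closed saturated set is $\hat{X}$.
\end{definition}

\begin{definition}
A \emph{$\delta$-path} is a finite or infinite sequence $\hat{x}_0, \hat{x}_1, \ldots$, with at least two terms, such that $\hat{x}_{i+1} \in F(\hat{W}^u_\delta(\hat{x}_i))$ for all $i$.
\end{definition}

We always take $\delta$ so small that $\delta' := \delta/(1 - \lambda)$ satisfies $\delta' \leq \eps_0$ and $C_1 \delta'^{\alpha} \leq 1$. Paths can be concatenated, and right translates of paths are paths. Every path ends on a true orbit that starts nearby:

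\begin{lemma}
\label{lem:shadow}
If $\hat{x}_0, \ldots, \hat{x}_n$ is a $\delta$-path, then $F^{-n}\hat{x}_n \in \hat{W}^u_{\delta'}(\hat{x}_0)$.
\end{lemma}

\begin{proof}
We have $F^{-i-1}\hat{x}_{i+1} \in \hat{W}^u_{\lambda^i \delta}(F^{-i}\hat{x}_i)$ for each $i$, and $\sum_i \lambda^i \delta \leq \delta'$.
\end{proof}

Conversely, a path can follow any nearby orbit segment, with errors that do not depend on its length:

\begin{lemma}
\label{lem:follow}
Given $\delta, \rho > 0$, there is $\sigma > 0$ with the following property. If $d(x, y) < \sigma$, $n \geq 1$ and $g \in G$, then there is a $\delta$-path from $(x, g)$ to a point
\[(y',\; h' \beta^n(y)\, h\, g) \qquad \text{with } d(y', f^n y),\ |h|,\ |h'| < \rho.\]
\end{lemma}

\begin{proof}
Let $z = [x, y]$. Move to $(z, H^u_{x,z}\, g)$ and apply $F^n$. By Lemma~\ref{lem:holonomy}(a), we arrive at the stated point with $y' = f^n z$, $h = H^s_{z,y}H^u_{x,z}$ and $h' = H^s_{f^n y, f^n z}$. The bounds follow from Lemma~\ref{lem:holonomy}(b).
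\end{proof}

Lastly, transitivity modulo $V$ lets us aim anywhere modulo $V$, at a bounded cost in $V$:

\begin{lemma}
\label{lem:aim}
Let $V$ be a closed normal subgroup of $G$ such that the induced extension by $G/V$ is transitive. Given $\delta, \rho, R > 0$, there is a compact set $Q \subset V$ with the following property. For all $x, y \in X$ and $q, q' \in O_R$, there is a $\delta$-path from $(x, q)$ to a point
\[(y',\; h q' v) \qquad \text{with } d(y', y) < \rho,\ |h| < \rho,\ v \in Q.\]
\end{lemma}

\begin{proof}
Fix $(x, y, q, q')$. By transitivity there are $z \in X$ and $n \geq 1$ for which $z$, $f^n z$ and $\beta^n(z)V$ are as close as we wish to $x$, $y$ and $q' q^{-1} V$. Follow this segment by Lemma~\ref{lem:follow}, with errors small in terms of $\rho$ and $R$. We reach a point $(y', g)$ with $y'$ close to $y$ and $gV$ close to $q'V$. It has the required form, and $|v|$ is bounded in terms of $|\beta^n(z)|$, $\rho$ and $R$. The same $z$ and $n$ serve for all nearby quadruples, so we conclude by compactness of $X^2 \times O_R^2$.
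\end{proof}

The lemma always applies to $V = G$, since $f$ is transitive.

\section{Construction of an open dense set of accessible cocycles}
\label{sec:accessible}

In this section we prove the following statement. Arguments of this type are classical for compact and abelian groups \cite{PP97, FMT05}.

\begin{proposition}
\label{prop:generic}
The accessible cocycles contain an open dense subset of $C^\alpha(X, G)$.
\end{proposition}

We first need small quadrilaterals whose holonomies can be perturbed independently.

\begin{lemma}
\label{lem:quadrilaterals}
There are a periodic point $p$, numbers $r_j \to 0$, and points $y_j \in W^u_{\eps_0}(p)$, $z_j \in W^s_{\eps_0}(p)$ and $w_j = [z_j, y_j]$, such that:
\begin{enumerate}[label=(\alph*)]
\item $y_j$, $z_j$ and $w_j$ are at distance $O(r_j)$ from $p$;
\item the open balls $B_j$ with center $w_j$ and radius $r_j$ are pairwise disjoint;
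\item if $x$ is one of the points $p, y_i, z_i, w_i$ and $f^k x \in B_j$, then $x = w_j$ and $k = 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be periodic, let $q \neq p$ be homoclinic to $p$, and let $\Omega$ be the closure of the orbit of $q$. Put $Z = W^s_{\eps_0}(p) \cup W^u_{\eps_0}(p)$. Any orbit homoclinic to that of $p$ meets a small enough neighborhood of $p$ only inside $Z$.

Let $\eps > 0$ be small. As $f$ is bi-Lipschitz near $X$, the orbit of $q$ contains points $y \in W^u_{\eps_0}(p)$ and $z \in W^s_{\eps_0}(p)$ whose distances to $p$ are comparable to $\eps$. Let $w = [z, y]$. Near $p$, the local leaves lie in $C^1$ discs almost parallel to the stable and unstable spaces at $p$. So in a chart centered at $p$ we have $w = y + z + o(\eps)$. Hence
\[d(w, Z \cup \Omega) \geq 2c\eps\]
for some $c > 0$ independent of $\eps$. On the other hand, the orbit of $w$ follows that of $y$ in the future and that of $z$ in the past, so
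\begin{equation}
\label{eq:near_omega}
d(f^k w, \Omega) \leq C \lambda^{|k|} \eps \qquad (k \in \Z).
\end{equation}
Thus $d(f^k w, w) \geq c\eps$ for $|k| \geq k_0$, with $k_0$ independent of $\eps$. For $0 < |k| < k_0$ we also have $d(f^k w, w) \geq c'\eps$, for some $c' \in (0, c]$. Indeed, either $f^k p \neq p$, or $f^k w - w = (D_p f^k - 1)w + o(\eps)$ with $D_p f^k - 1$ invertible.

Let $r = c'\eps$. The ball with center $w$ and radius $r$ stays at distance at least $r$ from $Z \cup \Omega$, and contains no $f^k w$ with $k \neq 0$.

Now carry this out for a rapidly decreasing sequence $\eps_j$. Then (a) and (b) hold. In (c), the points $p, y_i, z_i$ have their orbits in $\Omega$, so it remains to consider $w_i$ with $i \neq j$. If $i > j$, its orbit misses $B_j$ by \eqref{eq:near_omega}. If $i < j$, its orbit is homoclinic, so it lies in $Z$ near $p$ and again misses $B_j$.
\end{proof}

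\begin{proof}[Proof of Proposition~\ref{prop:generic}]
For large $j$, define
\[\Delta_j(\beta) := H^s_{z_j, p}\, H^u_{w_j, z_j}\, H^s_{y_j, w_j}\, H^u_{p, y_j}, \qquad \xi_j(\beta) := r_j^{-\alpha} \log \Delta_j(\beta).\]
By Lemma~\ref{lem:holonomy}(b) the $\xi_j(\beta)$ are bounded, and $\log \Delta_j$ is the sum of the logarithms of its four factors up to $O(r_j^{2\alpha})$. Fix a basis $e_1, \ldots, e_D$ of $\mathfrak{g}$, and extend it periodically to all indices. Let $M_i(\beta)$ be the matrix with columns $\xi_{iD+1}(\beta), \ldots, \xi_{iD+D}(\beta)$, and set
\[\mathcal{A} := \Big\{\beta : \limsup_{i \to \infty} |\det M_i(\beta)| > 0\Big\}.\]
By Lemma~\ref{lem:holonomy}(c), the set $\mathcal{A}$ is open.

Let us show that it is dense. The function
\[\eta(x) := \sum_j \max\big(r_j^\alpha - d(x, w_j)^\alpha,\, 0\big)\, e_j\]
is $\alpha$-H\"older, because the balls $B_j$ are disjoint. Let $\beta_t = \beta e^{t\eta}$. By Lemma~\ref{lem:quadrilaterals}(c), the only factor of $\Delta_j$ that changes with $t$ is $H^s_{y_j, w_j}$, which is multiplied on the left by $\exp(-t r_j^\alpha e_j)$. Hence
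\[M_i(\beta_t) = M_i(\beta) - tI + o(1) \qquad (i \to \infty).\]
If $M$ is a limit point of the $M_i(\beta)$, then $\det(M - tI) \neq 0$ for all small $t > 0$. So $\beta_t \in \mathcal{A}$ for these $t$.

Finally let $\beta \in \mathcal{A}$. If $\xi_j \to \xi$ along a subsequence, then $\Delta_j^{\lfloor s / r_j^\alpha \rfloor} \to \exp(s\xi)$ for every real $s$. Such limits $\xi$ span $\mathfrak{g}$, so the $\Delta_j$ generate a dense subgroup of $G$. Let $Y$ be a nonempty closed saturated set, with fibers $Y_x \subset G$. The fiber $Y_p$ is invariant under left multiplication by each $\Delta_j^{\pm 1}$, so it is empty or equal to $G$. The fibers over two nearby points, or over $x$ and $fx$, are left translates of one another. Since $f$ is transitive, all the fibers are translates of $Y_p$. Hence $Y = \hat{X}$.
\end{proof}

\section{Construction of a path with bounded displacement}
\label{sec:bounded}

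\begin{definition}
We call $\beta$ \emph{steerable} if, for every small $\delta > 0$ and every nonempty open $U \subset X$, there are a compact set $Q \subset G$ and an infinite $\delta$-path with infinitely many terms in $U \times Q$.
\end{definition}

Let $N$ be the intersection of the kernels of all continuous homomorphisms $G \to \R$. Then $G/N$ is a vector group, so $N$ is connected. This section is devoted to the following result.

\begin{proposition}
\label{prop:steer}
The cocycle $\beta$ is steerable in each of these cases:
\begin{enumerate}[label=(\Alph*)]
\item $G = \R^k$ with $k \geq 1$, and $\beta$ satisfies condition \ref{itm:sign};
\item the extension by $G/V$ is transitive, where $V \subset N$ is a closed normal subgroup of $G$ that is either compact, or a vector group on which $G$ acts irreducibly.
\end{enumerate}
\end{proposition}

In case (A) we put $V = G$, so that Lemma~\ref{lem:aim} applies in both cases. We fix $\delta$ and $U$ for the rest of the section.

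A \emph{return} is a $\delta$-path from a point of $X \times O_1$ to a point $(y, ov)$ with $y \in U$, $o \in O_1$ and $v \in V$. We regard this factorization as part of the data, and call $v$ the \emph{displacement}. By Lemma~\ref{lem:aim}, some return starts at each point of $X \times O_1$. Having reached $(y, ov)$, we may continue with a return from $(y, o)$, translated on the right by $v$. In this way returns can be chained indefinitely, and their displacements multiply.

If $V$ is compact, any infinite chain of returns proves the proposition. So from now on $V$ is a vector group. We give it a $G$-invariant Euclidean norm $\|\cdot\|$, and write its law additively when convenient. The next lemma is the form in which we use Smilga's procedure.

\begin{lemma}
\label{lem:greedy}
Suppose that there are $a, A > 0$ with the following property: for every $\hat{x} \in X \times O_1$ and every unit vector $u \in V$, some return from $\hat{x}$ has a displacement $w$ with
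\[\|w\| \leq A \qquad \text{and} \qquad \langle u, w \rangle \leq -a.\]
Then some infinite chain of returns has bounded total displacement.
\end{lemma}

\begin{proof}
When the total displacement is $v$, choose the next return for $u = v/\|v\|$ (for any $u$, if $v = 0$). Then
\[\|v + w\|^2 \leq \|v\|^2 - 2a\|v\| + A^2.\]
So the norm does not increase when it is at least $A^2/2a$. Starting from $0$, it never exceeds $A^2/2a + A$.
\end{proof}

We now distinguish three cases.

\subsection{Case where $G$ is a vector group}

\begin{proof}[Proof of Proposition~\ref{prop:steer} in case (A)]
By \ref{itm:sign} and compactness, there are $c > 0$ and finitely many periodic points $p_i$, with periods $n_i$ and sums $w_i = \beta^{n_i}(p_i)$, such that $\min_i \langle u, w_i \rangle \leq -c$ for every unit vector $u$.

Given $\hat{x}$ and $u$, choose $i$ realizing this minimum. Go near $p_i$ by Lemma~\ref{lem:aim}, follow its orbit for $m$ periods by Lemma~\ref{lem:follow}, and go to $U$ by Lemma~\ref{lem:aim}. This is a return with displacement $m w_i + E$, where $\|E\|$ is bounded independently of $m$, $i$ and $\hat{x}$. For $m$ large enough, Lemma~\ref{lem:greedy} applies.
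\end{proof}

\subsection{Case where $V$ is central}

In case (B), suppose that $G$ acts trivially on $V$. Then $V = \{v_t\}_{t \in \R}$ is a central line, with $\|v_t\| = |t|$. We begin by checking that it is distorted in $G$, by a classical averaging argument.

\begin{lemma}
\label{lem:distorted}
We have $\inf_{t > 0} |v_t|/t = 0$.
\end{lemma}

\begin{proof}
Suppose that this infimum $c$ is positive, and set
\[b(g) := \inf_{t \in \R} \big(|g v_t| - ct\big) \geq -|g|.\]
Then $|b(hg) - b(g)| \leq |h|$ and $b(v_s g) = b(g) + cs$. Let $\psi(h)$ be the value of a left-invariant mean on the bounded function $g \mapsto b(hg) - b(g)$. By invariance of the mean, $\psi$ is a homomorphism. It is continuous, since $|\psi(h)| \leq |h|$. But $\psi(v_s) = cs$, which contradicts $V \subset N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:steer} when $V$ is central]
Choose $y \in U$ and $\rho \leq 1$ such that the ball of radius $\rho$ about $y$ lies in $U$. Apply Lemma~\ref{lem:aim} with $R = 1$, and let $B$ bound the norm on the resulting set $Q$. By Lemma~\ref{lem:distorted} and subadditivity, there is $t > 0$ such that $L := \lceil |v_t| \rceil$ satisfies $LB \leq t/2$.

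Fix a sign, and choose $e = g_0, g_1, \ldots, g_L = v_{\pm t}$ with $g_{i+1}g_i^{-1} \in O_1$. Starting from any $(x_0, h_0) \in X \times O_1$, we construct a $\delta$-path through points
\[(x_i,\; h_i g_i u_i) \qquad \text{with } h_i \in O_1,\ u_i \in V,\ \|u_i\| \leq iB.\]
Lemma~\ref{lem:aim} gives a path from $(x_i, h_i)$ to a point $(x_{i+1}, h_{i+1} g_{i+1} g_i^{-1} v)$, with $x_{i+1} \in U$ and $\|v\| \leq B$. Translate it on the right by $g_i u_i$. Since $v$ is central, we obtain the next point, with $u_{i+1} = u_i + v$.

After $L$ steps we have a return whose displacement is within $t/2$ of $v_{\pm t}$. Both signs are available, so Lemma~\ref{lem:greedy} applies.
\end{proof}

\subsection{Case where $V$ is not central}

In this last case, $G$ acts on $V$ by isometries, irreducibly and nontrivially. Let $K$ be the closure of its image in the orthogonal group. For unit vectors $u, w \in V$, the function $k \mapsto \langle u, k^{-1} w \rangle$ on $K$ has mean zero and does not vanish identically. So it takes a negative value on the image of $G$. By compactness, there are $c > 0$ and a finite set $\Sigma \subset G$ such that
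\begin{equation}
\label{eq:rotate}
\min_{s \in \Sigma}\, \langle u, \Ad(s)^{-1} w \rangle \leq -c\, \|w\| \qquad \text{for all } u, w \in V \text{ with } \|u\| = 1.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:steer} when $V$ is not central]
Consider the set
\[\mathcal{V} := \{w \in V : \beta^n(z) \in O_2\, w \text{ for some } z \in X \text{ and } n \geq 1\}.\]

Suppose first that $\mathcal{V}$ is bounded. Take any infinite chain of returns from a point $(x, e)$, and let $(y, ov)$ be the end of one of them. By Lemma~\ref{lem:shadow}, this point is $F^n(z, h)$ for some $z$, some $n \geq 1$ and some $h \in O_1$. Then $\beta^n(z) = oh^{-1} \cdot hvh^{-1}$, so $hvh^{-1} \in \mathcal{V}$. Hence $\|v\|$ is bounded along the chain, as required.

Now suppose that $\mathcal{V}$ is unbounded. We fix the constants in this order:
\begin{itemize}
\item $\rho \leq 1$, such that $U$ contains a ball of radius $\rho$, and $\|\Ad(h)^{-1} - 1\| \leq c/2$ on $V$ whenever $|h| \leq 2\rho$;
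\item $\sigma$, given by Lemma~\ref{lem:follow} for $\delta$ and $\rho$;
\item $B$, a bound for the norm on the set $Q$ given by Lemma~\ref{lem:aim} for $\delta$, $\min(\rho, \sigma)$ and $R = 5 + \max_{s \in \Sigma} |s|$;
\item an orbit segment with $\beta^n(z) = qw$, where $q \in O_2$, $w \in V$ and $c\|w\|/2 \geq 2B + 1$.
\end{itemize}

Let $\hat{x} \in X \times O_1$, let $u$ be a unit vector, and let $s$ realize the minimum in \eqref{eq:rotate}. By Lemma~\ref{lem:aim}, go from $\hat{x}$ to a point $(z', h s v_1)$ with $d(z', z) < \sigma$, $|h| < \rho$ and $\|v_1\| \leq B$. Then follow the chosen segment by Lemma~\ref{lem:follow}. The $G$-coordinate becomes
\[h_2\, q\, w\, h_1 h s\, v_1 = (h_2 q h_1 h s) \cdot (w' + v_1), \qquad \text{where } w' := \Ad(h_1 h s)^{-1} w\]
and $|h_1|, |h_2| < \rho$. The first factor lies in $O_R$. So one more use of Lemma~\ref{lem:aim}, with $q' = e$, completes a return with displacement $w' + v_1 + v_2$, where $\|v_2\| \leq B$.

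By \eqref{eq:rotate} and the choice of $\rho$, we have $\langle u, w' \rangle \leq -c\|w\|/2$. Therefore
\[\langle u, w' + v_1 + v_2 \rangle \leq -1 \qquad \text{and} \qquad \|w' + v_1 + v_2\| \leq \|w\| + 2B,\]
and Lemma~\ref{lem:greedy} applies.
\end{proof}

\section{Proof of transitivity}
\label{sec:conclusion}

\begin{proposition}
\label{prop:brin}
A steerable and accessible cocycle is transitive.
\end{proposition}

\begin{proof}
We first show that $F$ has no wandering point. Let $(x, g) \in \hat{X}$ and $\rho > 0$. Let $U$ be the ball of radius $\rho$ about $x$, and take $\delta$ with $\delta' < \rho$ and $C_1 \delta'^\alpha < \rho$. Some $\delta$-path visits $U \times Q$ infinitely often, with $Q$ compact. Among these visits there is one, $(y_1, g_1)$, and a later one, $(y_2, g_2)$, with $|g_2 g_1^{-1}| < \rho$. Translating by $g_1^{-1} g$, we get a $\delta$-path from $(y_1, g)$ to $(y_2, g_2 g_1^{-1} g)$. By Lemma~\ref{lem:shadow}, some orbit segment of positive length has both its ends within $2\rho$ of $(x, g)$ in each coordinate.

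By Baire's theorem, the forward recurrent points are then dense in $\hat{X}$, and so are the backward recurrent points.

Let $\mathcal{O}$ be a nonempty open set, and $\mathcal{W} = \bigcup_{n \in \Z} F^n \mathcal{O}$. We claim that $\overline{\mathcal{W}}$ is saturated. Let $\hat{x} \in \overline{\mathcal{W}}$ and $\hat{y} \in \hat{W}^s_\eps(\hat{x})$, with $\eps$ small, and let $x, y$ be their projections to $X$. Choose forward recurrent points $\hat{x}_j = (x_j, g_j) \in \mathcal{W}$ tending to $\hat{x}$, and put
\[y_j = [y, x_j], \qquad \hat{y}_j = (y_j, H^s_{x_j, y_j}\, g_j).\]
Then $\hat{y}_j \to \hat{y}$. By Lemma~\ref{lem:holonomy}, $F^n \hat{y}_j$ tends to $\hat{x}_j$ along any sequence of times $n \to +\infty$ for which $F^n \hat{x}_j$ does. Since $\mathcal{W}$ is open and invariant, $\hat{y}_j \in \mathcal{W}$. Hence $\hat{y} \in \overline{\mathcal{W}}$. Unstable leaves are handled in the same way, with backward recurrent points.

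By accessibility, $\mathcal{W}$ is dense. So for any nonempty open $\mathcal{O}'$, the set $F^n \mathcal{O} \cap \mathcal{O}'$ is nonempty for some $n \in \Z$. It contains a forward recurrent point, so we may take $n \geq 1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Suppose that $\beta$ satisfies \ref{itm:sign} and \ref{itm:access}. We prove that it is transitive by induction on $\dim G$, the case of the trivial group being clear. If $N$ is trivial, then $G = \R^k$, and we conclude by Propositions~\ref{prop:steer}(A) and~\ref{prop:brin}.

Otherwise, we look for a subgroup $V$ of positive dimension as in Proposition~\ref{prop:steer}(B).
\begin{itemize}
\item If $N$ is semisimple, it is compact, because all eigenvalues of $\Ad$ have modulus $1$. We take $V = N$.
\item If not, consider the closed derived series of the radical of $N$. Its last nontrivial term is a closed connected abelian subgroup, normal in $G$. If its maximal torus is nontrivial, we take this torus for $V$. Otherwise it is a vector group, and we take a minimal nonzero $G$-invariant subspace.
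\end{itemize}
The induced cocycle with values in $G/V$ satisfies \ref{itm:sign}. It also satisfies \ref{itm:access}, since the preimage in $\hat{X}$ of a closed saturated set is closed and saturated. By induction it is transitive. So $\beta$ is steerable by Proposition~\ref{prop:steer}(B), and transitive by Proposition~\ref{prop:brin}.

Finally, let $\mathcal{A}$ be the open dense set of Proposition~\ref{prop:generic}. Then $\mathcal{A} \cap \mathcal{U}$ is open, dense in $\mathcal{U}$, and consists of transitive cocycles. By Proposition~\ref{prop:reduction} we have $\mathcal{A} \cap \mathcal{U} \subset \mathcal{S} \subset \mathcal{U}$. So it is open and dense in $\mathcal{S}$, which is the statement of the Conjecture.
\end{proof}

\section{Construction of a counterexample}
\label{sec:counter}

Now let $G = \SL_2(\R)$, and write $R_\theta$ for the rotation by the angle $\theta$. We take
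\[X = \R^2/\Z^2, \qquad f(s, t) = (5s + 2t,\; 2s + t), \qquad \beta_0(s, t) = R_{\pi(5s + 2t)} \begin{pmatrix} 2 & 0 \\ 0 & 1/2 \end{pmatrix} R_{-\pi s}.\]
Replacing $s$ by $s + 1$ changes the sign of both rotations, and replacing $t$ by $t + 1$ changes neither. So $\beta_0$ is a well-defined analytic cocycle.

It is \emph{uniformly hyperbolic}: it preserves two continuous line fields $E^+$ and $E^-$, expands the first exponentially and contracts the second. They are spanned by the columns of $R_{\pi s}$. In particular the line bundle $E^+$ is not orientable.

Uniform hyperbolicity is a $C^0$-open property, and the line fields vary continuously with the cocycle. So all cocycles near $\beta_0$ are uniformly hyperbolic with nonorientable $E^+$, and the same holds for all cocycles cohomologous to them. Theorem~\ref{thm:counter} thus follows from the next statement.

\begin{proposition}
Let $\beta$ be a uniformly hyperbolic cocycle over $f$, with nonorientable $E^+$. Then $\beta$ is not transitive, and the only subsemigroup with nonempty interior that contains its values is $G$.
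\end{proposition}

\begin{proof}
There is $n_0$ such that $\beta^n(x) \notin O_2$ for all $x$ and all $n > n_0$. Choose a nonempty open set $U \subset X$ disjoint from $fU, \ldots, f^{n_0}U$. Then $U \times O_1$ is disjoint from all its forward images, so $\beta$ is not transitive.

Let $S$ be a subsemigroup containing the values of $\beta$, and let $g \in \operatorname{int} S$. A line field that omits some direction is orientable, so $E^+$ takes every direction. Fix $x \in X$, and choose $y$ with $gE^+(y) = E^-(x)$. Since $f$ is mixing, there are $x_k \to x$ and $n_k \to \infty$ with $f^{n_k} x_k \to y$. Put $\gamma_k = \beta^{n_k}(x_k) \in S$. Along a subsequence, $\gamma_k/\|\gamma_k\|$ tends to a matrix $P$ of rank one, with kernel $E^-(x)$ and image $E^+(y)$.

The matrix $gP$ is nilpotent and nonzero, so $\tr(R_\theta\, gP)$ is a nonzero multiple of $\sin\theta$. By the intermediate value theorem, for large $k$ there is $\theta_k$ with $\tr(R_{\theta_k}\, g \gamma_k) = 0$, and we may take $\theta_k \to 0$. For large $k$, the element $R_{\theta_k}\, g \gamma_k$ lies in the interior of $S$. Having trace zero, it has order $4$. So the identity is interior to $S$, and $S = G$ because $G$ is connected.
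\end{proof}

\end{document}
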